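\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Affine-invariant point processes]{A structure theorem for $\ASL_d(\R)$-invariant point processes via a variational principle}
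\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a structure theorem for point processes in $\R^d$, $d\ge2$, whose law is invariant under $\ASL_d(\R)$. Every ergodic such process is the independent union of a Poisson process and a process whose points, apart from an arbitrarily small proportion, are located by a bounded number of real parameters in windows of any size. In particular, the Poisson processes are the only ergodic ones with absolutely continuous correlation measures. We also observe that the two conjectures of Fr\k{a}czyk and Machado on these processes are false. The main step is a characteristic factor theorem for stationary line processes. It implies Davidson's conjecture for ergodic line processes with absolutely continuous correlation measures.
\end{abstract}

\maketitle

\section{Introduction}

Fr\k{a}czyk and Machado \cite{fm} recently described the random subsets of $\Z^d$ whose law is invariant under $\ASL_d(\Z)=\SL_d(\Z)\ltimes\Z^d$. Their proof uses the Host--Kra--Ziegler structure theorem \cite{hk,z} in the non-ergodic form due to Jamneshan and Machado \cite{jm}.

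\begin{theorem}[\cite{fm}]\label{t:fm}
Let $d\ge3$ and let $\Lambda$ be an ergodic $\ASL_d(\Z)$-invariant random subset of $\Z^d$. For every $\varepsilon>0$ there is an invariant coupling of $\Lambda$ with a polynomial point process $\Lambda'$ such that $\Lambda\triangle\Lambda'$ has intensity at most $\varepsilon$. If $\Lambda$ is weakly mixing under translations, then it is a Bernoulli random set.
\end{theorem}

A polynomial point process draws a random polynomial map $P$ from $\Z^d$ to a torus, and then keeps each site $t$ independently with a probability depending on $P(t)$. Informally, finitely many real parameters and independent coin tosses account for all but an $\varepsilon$-fraction of $\Lambda$.

The question behind \cite{fm,jm} is the continuous one, raised by Marklof \cite[(20.2)]{marklof}: which point processes in $\R^d$ are invariant under $\ASL_d(\R)$? Examples include Poisson processes, random affine lattices and random cut-and-project sets. The processes supported on cut-and-project sets were classified by R\"uhr, Smilansky and Weiss \cite{rsw}. The aim of this paper is to prove that an \emph{arbitrary} invariant process splits into finitely many parameters and independent randomness, in the following sense. Throughout, a point process is a random locally finite set. Its \emph{tail} $\sigma$-algebra consists of the events that do not depend on any bounded region.

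\begin{definition}\label{d:afd}
A stationary point process $\Lambda$ in $\R^d$ is \emph{almost finite-dimensional} if for every $\varepsilon>0$ there is $D<\infty$ with the following property. For every integer $r\ge1$ there is $M$ such that, for all sufficiently small $\delta>0$, some random set $S\subset\R^d$ with at most $M$ points and at most $\delta^{-D}$ possible values satisfies
\[
\E\,\#\{x\in\Lambda\cap[0,r)^d:\dist(x,S)>\delta\}\le\varepsilon r^d .
\]
\end{definition}

The point is that $D$ does not depend on $r$. A Poisson process requires $D$ of order $r^d$. Our main result is the following.

\begin{theorem}\label{t:main}
Let $d\ge2$ and let $\Lambda$ be an ergodic $\ASL_d(\R)$-invariant point process in $\R^d$. Then $\Lambda$ has finite intensity, and there is an equivariant decomposition $\Lambda=\Lambda_{\mathrm P}\sqcup\Lambda_{\mathrm s}$ such that:
\begin{itemize}
\item[(i)] $\Lambda_{\mathrm P}$ is a Poisson process of constant (possibly zero) intensity, independent of $\Lambda_{\mathrm s}$;
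\item[(ii)] there is an equivariant, tail-measurable, purely atomic random measure $\sum_xp_x\delta_x$ such that, conditionally on the tail, $\Lambda_{\mathrm s}$ is obtained by keeping each atom $x$ independently with probability $p_x$;
\item[(iii)] $\Lambda_{\mathrm s}$ is almost finite-dimensional.
\end{itemize}
\end{theorem}

Part (iii) is the substance of the theorem. It yields a dichotomy of de Finetti type, with no assumption on moments, mixing or entropy.

\begin{corollary}\label{c:main}
Let $\Lambda$ be as in Theorem~\ref{t:main}. Either $\Lambda$ is a Poisson process, or there is $D<\infty$ such that, for every $k$, some Borel set $E_k\subset(\R^d)^k$ of Hausdorff dimension at most $D$ contains a $k$-tuple of distinct points of $\Lambda$ with positive probability. In particular, if all correlation measures of $\Lambda$ are absolutely continuous, then $\Lambda$ is a Poisson process.
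\end{corollary}

Fr\k{a}czyk and Machado \cite[Section~1.3]{fm} proposed two other dichotomies. They conjectured that an invariant process which is weakly mixing under translations is Poisson, and that an invariant process which is not Poisson meets a random cut-and-project set in some invariant coupling. Both fail for the process which Marklof \cite{farey} obtained as the local limit of the multidimensional Farey sequence.

\begin{proposition}\label{p:farey}
Let $d\ge2$, let $\mathcal L$ be a Haar-random unimodular lattice in $\R^d\times\R$, and put
\[
\Lambda_{\mathrm F}:=\{x/y:(x,y)\in\mathcal L,\ 0<y\le1\}.
\]
Then $\Lambda_{\mathrm F}$ is $\ASL_d(\R)$-invariant, mixing under translations, and not Poisson. In every translation-invariant coupling with a random cut-and-project set, the two sets are almost surely disjoint.
\end{proposition}

Thus the Host--Kra factors of the translation action, which are trivial for $\Lambda_{\mathrm F}$, do not control the continuous problem. We work instead with a different abelian subgroup. Write the points of $\R^d$ as $(a,b,c)\in\R\times\R\times\R^{d-2}$ and let $\R^2$ act by
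\begin{equation}\label{e:action}
T^{(y,t)}(a,b,c):=(a,\ b+at-y,\ c).
\end{equation}
We view $(a,b,c)$ as the line $y=at+b$, with slope $a$ and mark $c$. A point process invariant under \eqref{e:action} is then a \emph{stationary marked line process}, or equivalently a space-time invariant state of the one-dimensional ideal gas. The role of the Host--Kra factors is taken by the \emph{polynomial factor} $\cZ$. This is the largest factor whose orbits over a disc of radius $R$ can be described, to any fixed accuracy, by $O(\log R)$ bits; see Section~\ref{s:prelim}.

\begin{theorem}\label{t:lines}
Let $\xi$ be an ergodic stationary marked line process with locally finite intensity and, almost surely, no two lines of the same slope. Let $\cT$ be its tail $\sigma$-algebra and let $\eta:=\E(\xi\mid\cT)$ be its conditional intensity measure. Write $\eta=\eta^{\mathrm c}+\sum_a\eta_a$, where $\eta_a$ is the restriction of $\eta$ to the lines of slope $a$, and let $\xi_{\mathrm s}$ consist of the lines of $\xi$ whose slope satisfies $\eta_a\ne0$.
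\begin{itemize}
\item[(i)] The measure $\eta^{\mathrm c}$ is deterministic. Given $\cT$, the process $\xi$ is the union of the following independent pieces: a Poisson process of intensity $\eta^{\mathrm c}$ and, for each $a$ with $\eta_a\neq0$, at most one line, drawn from the subprobability measure $\eta_a$.
\item[(ii)] $\cT=\cZ$ modulo null sets.
\item[(iii)] Let $K\subset\R$ be a compact interval, $K'\subset\R^{d-2}$ a compact set and $\varepsilon>0$. There is $D<\infty$ such that, for every integer $V\ge1$ and all sufficiently small $\delta>0$, some random set $S\subset\R$ with at most $DV$ points and at most $\delta^{-D}$ possible values satisfies
\[
\E\,\#\{(a,b,c)\in\xi_{\mathrm s}\cap(K\times[0,V)\times K'):\dist(a,S)>\delta\}\le\varepsilon V .
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{c:lines}
If $\xi$ is as in Theorem~\ref{t:lines} and all its correlation measures are absolutely continuous, then $\xi$ is a Poisson process.
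\end{corollary}

Davidson \cite{davidson} conjectured that a stationary second-order line process without parallel lines is a mixture of Poisson processes. Kallenberg \cite{kcounter} disproved this using a random lattice. Positive results were obtained by Papangelou \cite{papangelou} and Kallenberg \cite{kflat} under regularity assumptions on the conditional law of the process in a bounded region given the whole exterior, and by Eyink and Spohn \cite{es} for states of finite entropy per unit volume. The hypothesis of Corollary~\ref{c:lines} is local and qualitative. Theorem~\ref{t:lines} shows that in every ergodic counterexample the slopes have a finite-dimensional part, as they do in Kallenberg's.

We do not identify the finite-dimensional parts with homogeneous spaces, so the algebraic half of Marklof's problem remains open. By Proposition~\ref{p:farey}, its answer must include projective constructions.

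The proof is variational. We maximize the failure of conditional independence, minus a strictly convex cost, over all systems at once. Two nearby orbits of a near-maximizer can be averaged to give a competitor, so their distance is bounded by a second difference of the functional. Since two lines cross only once, the main term of this second difference is a Hilbert--Schmidt form. It follows that only boundedly many new bits are needed each time the scale doubles.

The Hilbert--Schmidt step was suggested by the rank bound for design matrices of Barak, Dvir, Wigderson and Yehudayoff \cite{bdwy}. Our notion of complexity follows Ferenczi \cite{ferenczi} and Katok and Thouvenot \cite{kt}. For nilsystems, polynomial complexity is studied in \cite{hkm}, and rigidity of self-joinings near the diagonal in \cite{vj}.

\section{Preliminaries}\label{s:prelim}

A \emph{system} $\mathrm X=(X,\mu,T)$ is a measure-preserving Borel action of $\R^2$ on a standard probability space. Functions are real-valued, and equivariant maps are taken to be strictly equivariant on an invariant conull set. We write $z=(y,t)$ for points of $\R^2$ and $D_R$ for the closed disc of radius $R$ about the origin.

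\subsection*{The polynomial factor}

For $F\in L^2(\mu)$ put
\[
\rho(F):=\inf_{C}\ \limsup_{R\to\infty}\ \inf_\psi\Bigl(\frac1{|D_R|}\int_{D_R}\E\,|F(T^zx)-\psi(x,z)|^2\,dz\Bigr)^{1/2},
\]
where $\psi$ ranges over the measurable functions for which $x\mapsto\psi(x,\cdot)\in L^2(D_R)$ takes at most $R^C$ values. This is a $T$-invariant seminorm with $\rho(|F|)\le\rho(F)\le\norm F_2$. Its null space is therefore a closed invariant sublattice containing the constants, and so equals $L^2(\cZ)$ for an invariant $\sigma$-algebra $\cZ=\cZ(\mathrm X)$. We call $\cZ$ the \emph{polynomial factor}. For $\sigma>0$ we also use the seminorm
\[
[F]_\sigma:=\sup\{\E(FG):\norm G_2\le1,\ \rho(G)\le\sigma\}\le\norm F_2 .
\]

\begin{lemma}\label{l:poly}
Let $F\in L^2(\mu)$.
\begin{itemize}
\item[(i)] The quantities $\rho(F)$, $[F]_\sigma$ and $\E(F\mid\cZ)$ do not change when $F$ is lifted to an extension of $\mathrm X$.
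\item[(ii)] $\norm F_2\le[F]_\sigma+\rho(F)/\sigma$, and $[F]_\sigma\to\norm{\E(F\mid\cZ)}_2$ as $\sigma\to0$.
\item[(iii)] The transformation $T^{(1,0)}$ has zero entropy on $\cZ$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\mathrm X'$ be an extension. An approximant $\psi$ on $X'$ can be replaced by the approximant on $X$ which selects the value of $\psi$ nearest to $z\mapsto F(T^zx)$. Hence $\rho(F)$ is unchanged.

We next use a standard device from the theory of joinings; see, e.g., \cite{lrr}. Let $G\in L^2(X')$. On the $n$-fold relatively independent joining of $\mathrm X'$ over $\mathrm X$, the function $\frac1n\sum_iG(x_i')$ has $\rho$-seminorm at most $\rho(G)$ and lies within $n^{-1/2}\norm G_2$ of $\E(G\mid X)$. Thus $\rho(\E(G\mid X))\le\rho(G)$. Since $\E(FG)=\E(F\,\E(G\mid X))$, the other two assertions follow.

(ii) If $F\neq0$ and $\rho(F)\le\sigma\norm F_2$, take $G=F/\norm F_2$; otherwise the inequality is trivial. The sets $\{G:\norm G_2\le1,\ \rho(G)\le\sigma\}$ are convex and closed, hence weakly compact, and they decrease to the unit ball of $L^2(\cZ)$. This gives the limit.

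(iii) Let $B\in\cZ$ and let $\psi$ approximate $1_B$ with mean square error $\varepsilon$. By Fubini's theorem, there is $z\in D_{R/2}$ such that the mean square error over the points $z+(i,0)$, $1\le i\le R/2$, is $O(\varepsilon)$. Round $\psi$ to $\{0,1\}$. By Fano's inequality, the variables $1_B\circ T^{z+(i,0)}$ have joint entropy at most $C\log R+O(R\varepsilon\log(1/\varepsilon))$. Let $R\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection*{Line fields}

Fix a compact interval $K$ of slopes.

\begin{definition}
A \emph{line field} on $\mathrm X$ is a bounded Borel function $(x,a)\mapsto u_a(x)$ on $X\times K$ of the form
\[
u_a(T^{(y,t)}x)=p_{x,a}(y-at),
\]
such that for each $x$ the \emph{profile} $p_{x,a}$ vanishes identically for all but countably many $a$, and $\E\sum_a|u_a|<\infty$. We write
\[
\Sigma u:=\sum_au_a,\qquad\Sigma^\circ u:=\Sigma u-\E\Sigma u,\qquad\norm u_*^2:=\E\sum_au_a^2 .
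\]
The \emph{intensity} of $u$ is the measure $m_u(I):=\E\sum_{a\in I}u_a$ on $K$.
\end{definition}

The next lemma is a version of the second-order identities for line processes that go back to Davidson \cite{davidson}.

\begin{lemma}\label{l:pair}
Let $u,v\ge0$ be line fields on an ergodic system and let $\varphi\ge0$ be Borel. Then
\begin{equation}\label{e:pair}
\E\sum_{a\ne a'}\varphi(a,a')u_av_{a'}=\iint_{a\ne a'}\varphi(a,a')\,dm_u(a)\,dm_v(a').
\end{equation}
Consequently, every line field $h$ for which $m_{|h|}$ is non-atomic satisfies
\begin{equation}\label{e:var}
\norm{\Sigma^\circ h}_2=\norm h_* .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to take $\varphi=1_{I\times I'}$ for disjoint compact intervals $I,I'$. Define a finite measure on $X\times I$ by $\nu(H):=\E\sum_{a\in I}u_a(x)H(x,a)$. We claim that $\nu$ is invariant under the flow $(x,a)\mapsto(T^{(at,t)}x,a)$. With $\square:=[0,1)^2$ we have
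\[
\nu(H)=\E\sum_{a\in I}\int_\square u_a(T^zx)H(T^zx,a)\,dz .
\]
Cut $\square$ into the pieces $\square\cap(\square+(at,t)+n)$, $n\in\Z^2$, and use the $T^n$-invariance of $\mu$ to translate the $n$th piece by $-n$. The pieces reassemble to $\square+(at,t)$, which proves the claim.

For an interval $I''\subset I'$ put $V_{I''}:=\sum_{a'\in I''}v_{a'}$. The ergodic averages of $V_{I''}$ along $T^{(y,0)}$ converge almost everywhere, in both directions. The limit is $T$-invariant, because each $T^z$ shifts all profiles by bounded amounts. So it equals $\E V_{I''}$.

Now $\frac1R\int_0^RV_{I'}(T^{(at,t)}x)\,dt$ is the sum, over $a'\in I'$, of the means of the profiles of $v_{a'}$ between $0$ and $(a-a')R$. Split $I'$ into intervals $I''$ on which $|a-a'|$ varies by a factor at most $1+\varepsilon$, for every $a\in I$. Up to factors $1+\varepsilon$, the contribution of $I''$ lies between two of the above ergodic averages. Hence, for almost every $x$ and all $a\in I$, the flow averages of $V_{I'}$ tend to $\E V_{I'}$. The ergodic theorem for the non-negative function $V_{I'}$ gives $\nu(V_{I'})=\nu(1)\,\E V_{I'}$, which is \eqref{e:pair}. Expanding the square gives \eqref{e:var}.
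\end{proof}

\subsection*{Limit joinings}

Let $\mathrm X$ be ergodic, and suppose that it carries an equivariant line process $x\mapsto\xi(x)$ with slopes in $K$ and marks in a compact space. Assume that almost surely there are no parallel lines, and that the intensity is $\lambda(da)\,db$ with $\lambda$ finite and non-atomic. We take $X$ to be Polish, with $T$ continuous and $\xi$ vaguely continuous. In our applications $X$ can be taken to be a product of configuration spaces, so this is no restriction. Put
\[
\omega(w):=(\lambda\otimes\lambda)\{|a-a'|\le w\},
\]
so that $\omega(w)\to0$ as $w\to0$. Let $N_L(x)$ be the number of lines of $\xi(x)$ with $|b|\le L$. By Lemma~\ref{l:pair}, $N_L\in L^2(\mu)$.

Call a set $X_0\subset X$ of points without parallel lines \emph{uniform} if the following limits as $R\to\infty$ hold uniformly in $x\in X_0$: the average of $\delta_{T^zx}$ over $z\in D_R$ tends weakly to $\mu$, and for each integer $L$ the average of $N_L^2(T^zx)$ tends to $\E N_L^2$. By the pointwise ergodic theorem and Egorov's theorem, there are uniform sets of measure arbitrarily close to $1$.

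Consider radii $R_n\to\infty$ and tuples $(x_n^0,\dots,x_n^k)$ of one of two kinds:
\begin{itemize}
\item[(a)] points of a fixed uniform set;
\item[(b)] random points, each having law $\mu$.
\end{itemize}
For a function $\Theta$ on $D_1\times X^{k+1}$ write
\[
\Av_n\Theta:=\frac1{|D_{R_n}|}\int_{D_{R_n}}\E\,\Theta(z/R_n,T^zx_n^0,\dots,T^zx_n^k)\,dz .
\]
Along a subsequence, the measures $\Av_n$ converge weakly to a measure $\Pi$, which we call a \emph{limit joining}. It is invariant under the diagonal action which fixes the first coordinate $\zeta\in D_1$. Since $\mu$ is ergodic, in almost every ergodic component $\pi$ of $\Pi$ the coordinate $\zeta$ is constant and each $x^j$ has law $\mu$.

The functions $N_L^2(x^j)$ are asymptotically uniformly integrable. Hence $\Av_n\Theta\to\E_\Pi\Theta$ whenever $\Theta$ is $\Pi$-almost everywhere continuous and $|\Theta|\le C(1+\sum_jN_L(x^j))^2$. If $\Theta$ obeys this bound and is only upper semicontinuous, then $\limsup\Av_n\Theta\le\E_\Pi\Theta$. In case (b) the marginals are fixed, so by Lusin's theorem any finitely many Borel maps on $X$ may be treated as continuous. We often write $R$ for $R_n$.

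Lines whose slopes differ by $o(1)$ become parallel in the limit. The next lemma shows that this essentially happens only when the slopes differ by $O(1/R)$.

\begin{lemma}\label{l:parallel}
Let $L\ge W\ge1$ and $w>0$. Let $\Theta_n$ count the pairs $(\ell,\ell')\in\xi(x^i)\times\xi(x^j)$ with $|b|,|b'|\le W$ and $L/R_n<|a-a'|\le w$. Then
\[
\limsup_n\Av_n\Theta_n\le C_KW^2\bigl(\lambda(K)/L+\omega(w)\bigr).
\]
\end{lemma}

\begin{proof}
The \emph{$W$-strip} of a line is $\{|y-at-b|\le W\}$. Let $\ell\in\xi(x_n^i)$ and $\ell'\in\xi(x_n^j)$ have slope difference $\phi\in(L/R,w]$, and suppose that their $W$-strips meet at a point of $D_R$. The intersection of these strips has area $4W^2/\phi$. The $L$-strip of $\ell$ meets the $W$-strip of $\ell'$ in area $4LW/\phi$. On this larger parallelogram $t$ varies by at most $2(L+W)/\phi\le4R$, so for large $n$ it lies in $D_{CR}$, with $C=C(K)$.

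Thus $\Av_n\Theta_n$ is at most $C^2W/L$ times the average over $D_{CR}$ of the number of pairs with $|b|\le L$, $|b'|\le W$ and $|a-a'|\le w$. This count is upper semicontinuous. Pass to a limit joining for the radii $CR_n$. In each ergodic component, the pairs with $a=a'$ contribute at most $2W\lambda(K)$, and the others contribute $4LW\omega(w)$ by \eqref{e:pair}.
\end{proof}

\section{Proof of Theorem \ref{t:lines}}

The core of the proof is an inequality for generating functionals. We use the following setting.
\begin{itemize}
\item $K$ is a compact interval, $m$ is a finite non-atomic measure on $K$, and $A:=2e^{m(K)}$.
\item A line field $u$ on an ergodic system is \emph{admissible} if $0\le u\le1$, $m_u\le m$, and each profile is Lipschitz and compactly supported.
\item $P(u):=\prod_a(1-u_a)$. The products $P_a(u)$ and $P_{aa'}(u)$ omit the indicated factors.
\item $J(u):=e^{\E\Sigma u}\,\E P(u)$.
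\end{itemize}

\begin{lemma}\label{l:lip}
Admissible fields $u,v$ on the same system satisfy
\[
|J(u)-J(v)|\le A\norm{\Sigma^\circ(u-v)}_2=A\norm{u-v}_* .
\]
\end{lemma}

\begin{proof}
Put $h:=v-u$ and $f:=u+sh$ for $0\le s\le1$. Since $P_a(f)=P(f)+f_aP_a(f)$,
\[
\frac d{ds}J(f)=-e^{\E\Sigma f}\,\E\Bigl(P(f)\,\Sigma^\circ h+\sum_ah_af_aP_a(f)\Bigr).
\]
We have $\sum_af_aP_a(f)\le1$, as this is the probability that exactly one of a family of independent events occurs. So the last sum is at most $\max_a|h_a|$ in absolute value. Now apply \eqref{e:var}.
\end{proof}

We shall show that this bound improves itself, with the same constant.

\begin{proposition}\label{p:key}
Admissible fields $u,v$ on the same system satisfy
\[
|J(u)-J(v)|\le A\norm{\E(\Sigma^\circ(u-v)\mid\cZ)}_2 .
\]
\end{proposition}

\subsection*{The variational problem}

Fix $\theta,\sigma>0$ and define
\[
\Phi(u,v):=J(u)-J(v)-A[\Sigma^\circ(u-v)]_\sigma-\theta\,\E\sum_a\bigl(u_a+v_a+u_a^{4/3}+v_a^{4/3}\bigr).
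\]
Let $\Phi_*<\infty$ be the supremum of $\Phi$ over all admissible pairs on all ergodic systems. It suffices to prove
\begin{equation}\label{e:goal}
\Phi_*\le0 .
\end{equation}
Indeed, Proposition~\ref{p:key} then follows by letting $\theta,\sigma\to0$, using Lemma~\ref{l:poly}(ii), and exchanging $u$ and $v$. In the proof of \eqref{e:goal}, constants $C$ without subscripts depend only on $K$, $m$ and $\theta$.

Put $S_0:=(2A/\theta)^2$. An admissible field $u$ is \emph{regular} if $\E\,\#\{a:u_a>0\}\le S_0$ and there is $W\ge1$ such that every non-zero profile is $W$-Lipschitz, has support of diameter at most $W$, and has maximum at least $1/W$.

\begin{lemma}\label{l:regular}
$\Phi_*$ is the supremum of $\Phi$ over pairs of regular fields.
\end{lemma}

\begin{proof}
Let $(u,v)$ be admissible. The function $S(s):=\E\,\#\{a:u_a>s\}$ is non-increasing and right-continuous. Let $s_0\ge0$ be minimal with $S(s_0)\le S_0$, and put $h:=\min(u,s_0)$. Then $\E\Sigma h\ge s_0S_0$, so
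\[
\norm h_*^2\le s_0\,\E\Sigma h\le(\E\Sigma h)^2/S_0 .
\]
Replace $u$ by $u-h$. The first three terms of $\Phi$ change by at most $2A\norm h_*\le\theta\,\E\Sigma h$ in total, and the last term increases by at least $\theta\,\E\Sigma h$. So $\Phi$ does not decrease. Do the same for $v$.

Finally, delete the profiles which violate the conditions involving $W$. By dominated convergence and Lemma~\ref{l:lip}, the resulting change in $\Phi$ tends to $0$ as $W\to\infty$.
\end{proof}

We have no control over $W$. It is therefore essential that the constants in Lemmas~\ref{l:taylor} and~\ref{l:spread} do not depend on it.

\subsection*{The second difference}

For $p,p'\in[0,1]$, let $\cl(p,p')$ be the point of $[-p/2,p/2]$ nearest to $p'-p$. This is a Lipschitz function which vanishes for $p=0$.

\begin{lemma}\label{l:taylor}
Let $u^0,u^1,u^2$ be regular fields on an ergodic system. For $j=1,2$ put $h^j:=\cl(u^0,u^j)$, and let
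\begin{gather*}
B:=\sum_{a\ne a'}P_{aa'}(u^0)\,(h^1_a-h^2_a)(h^1_{a'}-h^2_{a'}),\\
q_a^2:=\sum_{j=1,2}\bigl|(u_a^j)^{2/3}-(u_a^0)^{2/3}\bigr|^2,\qquad Q:=\E\sum_aq_a^2 .
\end{gather*}
Then
\[
\Bigl|\E\Bigl(P(u^1)+P(u^2)-2P\bigl(\tfrac{u^1+u^2}2\bigr)-\tfrac14B\Bigr)\Bigr|\le CQ^{5/4}.
\]
\end{lemma}

\begin{proof}
Put $g^j:=u^j-u^0-h^j$. The number $u^0_a+h^j_a$ lies between $u^0_a$ and $u^j_a$, and within $u_a^0/2$ of $u_a^0$. Moreover, $g^j_a=0$ unless $|u^j_a-u^0_a|>u^0_a/2$. Hence
\[
|h_a|\le\min\bigl(u^0_a/2,\ Cq_a(u_a^0)^{1/3}\bigr),\qquad|g_a|\le Cq_a^{3/2}
\]
when $(h,g)$ is $(h^1,g^1)$, $(h^2,g^2)$ or their mean. We expand $P(u^0+h+g)$ in these three cases. All arguments of $P$ below take values in $[0,1]$.

First, $P_a$ is $1$-Lipschitz in each variable, so
\[
\Bigl|P(u^0+h+g)-P(u^0+h)+\sum_ag_aP_a(u^0)\Bigr|\le C\sum_{a\ne a'}q_a^{3/2}q_{a'} .
\]
The support of $q$ has expected size at most $3S_0$. By \eqref{e:pair} and H\"older's inequality, the right side has expectation at most $CQ^{3/4}Q^{1/2}$.

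Next let $U:=\Sigma u^0$ and $N:=\#\{a:u^0_a>0\}$. Since $u^0+sh\ge u^0/2$ for $0\le s\le1$, Taylor's formula gives
\[
P(u^0+h)=P(u^0)-\sum_ah_aP_a(u^0)+\frac12\sum_{a\ne a'}h_ah_{a'}P_{aa'}(u^0)+\mathcal R,
\]
where, summing over distinct $a,a',a''$,
\[
|\mathcal R|\le Ce^{-U/2}\sum|h_ah_{a'}h_{a''}|\le Ce^{-U/2}\Bigl(\sum q_a^2q_{a'}^2q_{a''}^2\Bigr)^{1/2}\Bigl(\sum_a(u^0_a)^{2/3}\Bigr)^{3/2}.
\]
The last factor is at most $UN^{1/2}$. The preceding triple sum is $\operatorname{tr}\mathsf M^3\le(\operatorname{tr}\mathsf M^2)^{3/2}$ for the symmetric matrix $\mathsf M=(q_aq_{a'}1_{a\ne a'})$. Lemma~\ref{l:pair} gives $\E\operatorname{tr}\mathsf M^2\le Q^2$ and $\E N^2\le S_0+S_0^2$. Therefore
\[
\E|\mathcal R|\le C(\E\operatorname{tr}\mathsf M^2)^{3/4}(\E N^2)^{1/4}\le CQ^{3/2}\le CQ^{5/4},
\]
where we used $Q\le4S_0$. In the second difference the constant and linear terms cancel, and the quadratic terms leave $B/4$.
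\end{proof}

\subsection*{Comparing orbits at a finite scale}

Let $(u,v)$ be a regular pair. Write each non-zero profile of $u$ as $p(\cdot-b)$, where $b$ is the midpoint of the convex hull of its support. The triples $\ell=(a,b,p)$ form a line process without parallel lines and with marks in a compact space of functions. Since $\int p\ge W^{-3}$, its slope intensity satisfies $\lambda\le W^3m$.

By Lemma~\ref{l:poly}(i), we may replace $\mathrm X$ by the factor generated by this process and its analogue for $v$. Thus $X$ is a space of pairs of configurations. Until \eqref{e:goal} is proved, limit joinings are of kind (a), for a set that is uniform for both processes. The next three lemmas are stated for $u$ and apply equally to $v$.

We write $\ell\in x$ for the lines of $u$, and $u_\ell(x):=p(-b)$. For a tolerance $s\ge0$ put
\[
u(x,a;s):=\max\{u_\ell(x):\ell\in x,\ |a_\ell-a|\le s\},
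\]
with $\max\emptyset=0$, so that $u(x,a;0)=u_a(x)$. For $\ell\in x$ let
\[
f_\ell:=\bigl(u_\ell(x)^{2/3}-u(x',a_\ell;s)^{2/3}\bigr)_+^2,\qquad h_\ell(x'):=\cl\bigl(u_\ell(x),u(x',a_\ell;s)\bigr).
\]
Given a continuous function $\chi:D_1\times K^2\to[0,1]$, we consider three observables:
\begin{align*}
\Delta_s(x,x')&:=\sum_{\ell\in x}f_\ell,\\
H_s(\zeta,x,x')&:=\sum_{\ell\ne\ell'\in x}\chi(\zeta,a_\ell,a_{\ell'})f_\ell f_{\ell'},\\
B_s(x,x',x'')&:=\sum_{\ell\ne\ell'\in x}P_{\ell\ell'}(x)\bigl(h_\ell(x')-h_\ell(x'')\bigr)\bigl(h_{\ell'}(x')-h_{\ell'}(x'')\bigr).
\end{align*}
Here $P_{\ell\ell'}(x)$ is the product of $1-u_{\ell''}(x)$ over the other lines $\ell''\in x$.

\begin{lemma}\label{l:transfer}
There is a function $\epsilon(L)$, depending only on $u$ and tending to $0$ as $L\to\infty$, with the following property. If $\Theta_s$ is one of these observables, evaluated on coordinates of a limit joining $\Pi$, then
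\[
\limsup_n\bigl|\Av_n\Theta_{L/R_n}-\E_\Pi\Theta_0\bigr|\le\epsilon(L).
\]
\end{lemma}

\begin{proof}
Let $N$ be the total number of lines with $|b|\le W$ in the configurations involved. Then $|\Theta_s|\le(1+N)^2$, and $\Theta_s=\Theta_{s'}$ unless two of these lines have slope difference in $(s,s']$. For all but countably many $w>0$, the function $\Theta_w$ is $\Pi$-almost everywhere continuous, so $\Av_n\Theta_w\to\E_\Pi\Theta_w$. Also $\E_\Pi\Theta_w\to\E_\Pi\Theta_0$ as $w\to0$, by dominated convergence.

By Lemma~\ref{l:parallel}, the set where $\Theta_w\ne\Theta_{L/R_n}$ has asymptotic $\Av_n$-measure $O_u(1/L+\omega(w))$. The modulus of uniform integrability of $(1+N)^2$ depends only on the law of $N_W$. Letting $w\to0$ proves the lemma.
\end{proof}

Lemma~\ref{l:taylor} applies to each ergodic component of a limit joining separately. To integrate its error term, we must show that the discrepancy between two nearby orbits cannot concentrate in a small part of the disc.

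\begin{lemma}\label{l:spread}
Suppose that $\E_\Pi(\Delta_0(x,x')+\Delta_0(x',x))\le\delta^2$ for two coordinates $x,x'$ of a limit joining $\Pi$. Then for every $\tau>0$,
\[
\int\bigl(\E_\pi\Delta_0(x,x')\bigr)^{5/4}\,d\pi\le\tau^{1/4}\delta^2+C_\tau\delta^4,
\]
where the integral is over the ergodic components of $\Pi$, and $C_\tau$ depends only on $\tau$, $K$ and $m$.
\end{lemma}

\begin{proof}
For $\zeta\in D_1$, let $\mathrm{ch}(\zeta,a)$ be the length of $\{t:\zeta+(at,t)\in D_1\}$. If $\mathrm{ch}(\zeta,a)<2r$ with $r$ small, then $|\zeta|\ge1/2$ and $|\zeta\cdot(a,1)|\le Cr$. For fixed $\zeta$, this confines $a$ to an interval of length $O(r)$. Since $m$ is non-atomic, we can fix $r=r(\tau,K,m)\in(0,1)$ such that all these intervals, and all intervals of length $4r$, have $m$-measure at most $\tau/4$. Choose $\chi$ to be $1$ when $\mathrm{ch}(\zeta,a)$, $\mathrm{ch}(\zeta,a')$ and $|a-a'|$ are all at least $2r$, and $0$ when one of them is at most $r$.

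In a component $\pi$, let $e$ be the intensity of the line field $f$ with tolerance $0$. Then $e\le m$ and $e(K)=\E_\pi\Delta_0(x,x')$. If $e(K)\ge\tau$, then \eqref{e:pair} gives
\[
\E_\pi H_0=\iint\chi\,de\,de\ge\bigl(e(K)-\tfrac\tau4\bigr)\bigl(e(K)-\tfrac\tau2\bigr)\ge\tfrac38\tau^{3/4}e(K)^{5/4}.
\]
The components with $e(K)<\tau$ contribute at most $\tau^{1/4}\delta^2$. It therefore suffices to prove
\begin{equation}\label{e:H}
\E_\Pi H_0\le C_\tau\delta^4 .
\end{equation}
Fix $L\ge W$. We estimate $\Av_nH_{L/R}$ in three steps.

\smallskip
\noindent\emph{Matching the lines.}
Only the $O_u(R)$ lines of $x_n$ whose $W$-strips meet $D_R$ contribute. Call a line of $x_n$ and a line of $x_n'$ \emph{partners} if their slopes differ by at most $L/R$ and their intercepts by at most $3L$. The second condition follows from the first if their strips meet in $D_R$. Call a line \emph{crowded} if another line of the same configuration has slope within $2L/R$ and intercept within $6L$ of its own.

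Only $o(R)$ lines with intercept $O(R)$ are crowded. Indeed, such a line stays within $8L$ of its companion for $|t|\le R$. On the other hand, for every $w>0$, the number of pairs of distinct lines with $|b|,|b'|\le9L$ and $|a-a'|\le w$ has asymptotic average $O(L^2\omega(w))$ over large discs, by \eqref{e:pair}.

If a line has two partners, then both are crowded. So at the cost of discarding $o(R)$ lines of $x_n$, we may assume that neither $\ell$ nor any partner of $\ell$ is crowded. Two strips with slope difference at least $r$ meet in area at most $4W^2/r$. The discarded lines therefore contribute $o(1)$ to $\Av_nH_{L/R}$.

Each remaining line $\ell$ has at most one partner $\ell^*$, and then $\ell$ is the only partner of $\ell^*$. Write $g_\ell(y,t):=p(y-at-b)^{2/3}$ for $\ell=(a,b,p)$, and put $g_{\ell^*}:=0$ if there is no partner. On $D_R$ we have $f_\ell=(g_\ell-g_{\ell^*})_+^2$, and likewise with the roles of the two configurations reversed. By Lemma~\ref{l:transfer},
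\begin{equation}\label{e:total}
\sum_\ell\int_{D_R}|g_\ell-g_{\ell^*}|^2\le\bigl(\delta^2+2\epsilon(L)+o(1)\bigr)|D_R| .
\end{equation}

\smallskip
\noindent\emph{The discrepancy along one line.}
Put $\gamma_\ell(t):=\norm{g_\ell(\cdot,t)-g_{\ell^*}(\cdot,t)}_{L^2(\R)}$. By the choice of $\chi$, the line $\ell$ contributes only if its strip contains a parallel chord of $D_R$ on which $t$ varies by at least $rR$. The middle half of this chord corresponds to a time interval $I$ of length at least $rR/2$. For large $n$, the strips of $\ell$ and $\ell^*$ lie inside $D_R$ at all times in $I$.

We have $\gamma_\ell(t)=\norm{\varphi-U_t\varphi^*}_2$ for two functions $\varphi,\varphi^*$ on $\R$ and a one-parameter group of translations $U_t$. Let $|t|\le R$, let $s$ lie in the middle third of $I$, and put $j:=\lceil12/r\rceil$ and $h:=(t-s)/j$. Then $s+h\in I$, and
\[
\gamma_\ell(t)\le\gamma_\ell(s)+j\norm{U_h\varphi^*-\varphi^*}_2\le(j+1)\gamma_\ell(s)+j\gamma_\ell(s+h).
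\]
The map $s\mapsto s+h$ has derivative at least $1/2$. Squaring and averaging over $s$, we obtain
\begin{equation}\label{e:sup}
\Gamma_\ell:=\sup_{|t|\le R}\gamma_\ell(t)^2\le\frac{C_\tau}R\int_{D_R}|g_\ell-g_{\ell^*}|^2 .
\end{equation}

\smallskip
\noindent\emph{Crossings.}
Suppose that $|a_\ell-a_{\ell'}|\ge r$ and that the two strips meet at a point of $D_R$ with time coordinate $t_0$. Their intersection has diameter bounded independently of $n$. On it, $g_{\ell^*}$ is uniformly within $o(1)$ of the function which agrees with it at time $t_0$ and is constant along lines of slope $a_\ell$. The same holds for $\ell'$. A linear change of variables now gives
\[
\int_{D_R}f_\ell f_{\ell'}\le r^{-1}\gamma_\ell(t_0)^2\gamma_{\ell'}(t_0)^2+o(1)\le r^{-1}\Gamma_\ell\Gamma_{\ell'}+o(1),
\]
uniformly in $\ell,\ell'$. Summing over the $O_u(R^2)$ contributing pairs and using \eqref{e:total} and \eqref{e:sup}, we find
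\[
\limsup_n\Av_nH_{L/R}\le C_\tau\bigl(\delta^2+2\epsilon(L)\bigr)^2 .
\]
Apply Lemma~\ref{l:transfer} and let $L\to\infty$ to obtain \eqref{e:H}.
\end{proof}

The quadratic term is handled by compactness. Here the constants may depend on $u$.

\begin{lemma}\label{l:compact}
For every $\varepsilon>0$ there is $M=M(u,\varepsilon)$ with the following property. For every $k$ and every limit joining $\Pi$ of $(x_n^0,\dots,x_n^k)$, the set $\{1,\dots,k\}$ can be split into at most $M$ classes so that
\[
|\E_\Pi B_0(x^0,x^i,x^j)|\le\varepsilon
\]
whenever $i$ and $j$ lie in the same class.
\end{lemma}

\begin{proof}
Fix $L\ge W$ with $\epsilon(L)\le\varepsilon/4$. By Lemma~\ref{l:transfer}, it suffices to bound $|\Av_nB_{L/R}|$ by $3\varepsilon/4$ along a subsequence. By \eqref{e:pair}, we can fix $w>0$, depending only on $u$ and $\varepsilon$, such that the pairs with $|a_\ell-a_{\ell'}|\le w$ contribute at most $\varepsilon/4$ for large $n$.

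Let $\ell$ be one of the $O_u(R)$ lines of $x_n^0$ whose strips meet $D_R$. Along the orbit of $(x^0_n,x^j_n)$, the quantity $h_\ell$ is a function of $z$ supported in the strip of $\ell$. Use the coordinates
\[
(y-a_\ell t-b_\ell,\ t/R)\in[-W,W]\times[-1,1].
\]
In these coordinates, every line with slope within $L/R$ of $a_\ell$ gives an $O(WL)$-Lipschitz function. Hence so does their maximum, and so does $h_\ell$.

By the Arzel\`a--Ascoli theorem, there is a finite family $\mathcal F$ of functions on this rectangle, bounded by $1$ and depending only on $u$ and $\varepsilon$, which is so dense that replacing each $h_\ell$ by a nearest member $\varphi^j_\ell\in\mathcal F$ changes the average by at most $\varepsilon/4$. Here we use that $\Av_nN_W^2(x^0)\to\E N_W^2$.

Let $V^j$ be the vector, indexed by pairs $(\ell,\varphi)$, which equals $R^{-1/2}$ if $\varphi=\varphi^j_\ell$ and $0$ otherwise. Its Euclidean norm is $O_u(1)$. The remaining sum equals $\langle\mathsf A(V^i-V^j),V^i-V^j\rangle$, where
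\[
\mathsf A_{(\ell,\varphi),(\ell',\varphi')}:=1_{|a_\ell-a_{\ell'}|>w}\,\frac R{|D_R|}\int_{D_R}P_{\ell\ell'}(T^zx^0_n)\,\varphi(z)\varphi'(z)\,dz
\]
and $\varphi,\varphi'$ are placed on the strips of $\ell,\ell'$. The matrix $\mathsf A$ does not depend on $i$ and $j$.

The two strips meet in area at most $4W^2/w$, so the entries of $\mathsf A$ are $O_{u,\varepsilon}(1/R)$. As there are $O_{u,\varepsilon}(R)$ rows, the Hilbert--Schmidt norm of $\mathsf A$ is $O_{u,\varepsilon}(1)$. Thus only boundedly many singular values exceed any given threshold. The image under $\mathsf A$ of a ball of radius $O_u(1)$ can therefore be covered by a number of balls of any given radius that does not depend on $n$. Take this radius small enough, classify $j$ by a ball containing $\mathsf AV^j$, and pass to a subsequence on which the classes are constant.
\end{proof}

\subsection*{Induction on scales}

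For a regular pair $(u,v)$ put $G:=(\sum_au_a^{2/3},\sum_av_a^{2/3})$, and define pseudometrics on $X$ by
\[
d_R(x,x')^2:=\frac1{|D_R|}\int_{D_R}|G(T^zx)-G(T^zx')|^2\,dz .
\]
In each ergodic component of a limit joining, $G(x^i)-G(x^j)$ has mean zero. Hence \eqref{e:var} gives $d_{R_n}(x^i_n,x^j_n)^2\to\E_\Pi Q_{ij}$, where
\[
Q_{ij}:=\sum_a\bigl|u_a(x^i)^{2/3}-u_a(x^j)^{2/3}\bigr|^2+\sum_a\bigl|v_a(x^i)^{2/3}-v_a(x^j)^{2/3}\bigr|^2 .
\]

\begin{lemma}\label{l:cover}
Let $\delta>0$ be sufficiently small in terms of $K,m,\theta$. Let $(u,v)$ be regular with $\Phi(u,v)\ge\Phi_*-\delta^3$, and let $X_0$ be a uniform set. Then there is $M$ such that, for all large $R$, every ball of radius $\delta$ in $(X_0,d_R)$ is covered by $M$ balls of radius $\delta/2$.
\end{lemma}

\begin{proof}
Let $M:=M(u,\delta^3)M(v,\delta^3)$, as in Lemma~\ref{l:compact}. If the conclusion fails, there are $R_n\to\infty$ and $x_n^0,\dots,x_n^{M+1}\in X_0$ with
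\[
d_{R_n}(x_n^0,x_n^j)\le\delta,\qquad d_{R_n}(x_n^i,x_n^j)>\delta/2\qquad(1\le i\ne j\le M+1).
\]
Let $\Pi$ be a limit joining, and choose $i\ne j$ in the same class for both $u$ and $v$.

On an ergodic component $\pi$ of $\Pi$, the fields
\[
\bar u:=\tfrac12\bigl(u(x^i)+u(x^j)\bigr),\qquad\bar v:=\tfrac12\bigl(v(x^i)+v(x^j)\bigr)
\]
are admissible, with the same intensities as $u$ and $v$. By Lemma~\ref{l:poly}(i) and the triangle inequality, $[\Sigma^\circ(\bar u-\bar v)]_\sigma\le[\Sigma^\circ(u-v)]_\sigma$. There is also an absolute constant $c_0>0$ with
\[
\tfrac12\bigl(p^{4/3}+q^{4/3}\bigr)-\bigl(\tfrac{p+q}2\bigr)^{4/3}\ge c_0|p^{2/3}-q^{2/3}|^2\qquad(p,q\ge0),
\]
since both sides are comparable to $|p-q|^2(p+q)^{-2/3}$. The inequality $\Phi(\bar u,\bar v)\le\Phi_*\le\Phi(u,v)+\delta^3$ therefore gives
\[
c_0\theta\,\E_\pi Q_{ij}\le\delta^3+\bigl(J(u)-J(\bar u)\bigr)-\bigl(J(v)-J(\bar v)\bigr).
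\]

Apply Lemma~\ref{l:taylor} to $u(x^0),u(x^i),u(x^j)$. It shows that $J(u)-J(\bar u)$ differs by at most $CQ^{5/4}$ from $\frac18e^{\E\Sigma u}\,\E_\pi B_0(x^0,x^i,x^j)$. Here $Q$ is the sum of $\E_\pi\Delta_0$ over the four pairs $(x^0,x^i)$, $(x^i,x^0)$, $(x^0,x^j)$ and $(x^j,x^0)$, and the factor $e^{\E\Sigma u}$ does not depend on $\pi$. The same holds for $v$. Integrating over $\pi$ and using Lemmas~\ref{l:spread} and~\ref{l:compact}, we obtain
\[
c_0\theta\,\delta^2/4\le C\bigl(\delta^3+\tau^{1/4}\delta^2+C_\tau\delta^4\bigr).
\]
None of the constants depends on $(u,v)$. Choosing first $\tau$ and then $\delta$ small gives a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Let $\delta$ be small. Choose $(u,v)$ as in Lemma~\ref{l:cover}, which is possible by Lemma~\ref{l:regular}, and let $X_0$ be a uniform set of measure greater than $1-\varepsilon$. The averages of $|G|^2$ over discs converge uniformly on $X_0$, so thin annuli contribute little. Thus there is $\kappa>0$ such that
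\[
d_{R'}(x,x')^2\le d_R(x,x')^2+\delta^2/2
\]
for $x,x'\in X_0$ and $R\le R'\le(1+\kappa)R$, once $R$ is large. By Lemma~\ref{l:cover}, for all $R$ beyond some $R_0$, every $\delta$-ball of $(X_0,d_R)$ is covered by $M$ $\delta$-balls of $(X_0,d_{R'})$.

By separability, a set $X_1\subset X_0$ of measure greater than $1-\varepsilon$ is covered by finitely many $\delta$-balls for $d_{R_0}$. By induction, $X_1$ is covered by polynomially many $\delta$-balls of $(X_0,d_R)$ as $R\to\infty$.

Let $F:=\Sigma^\circ(u-v)$. We have $|p-q|\le\frac32|p^{2/3}-q^{2/3}|$ on $[0,1]$. So \eqref{e:var} gives $\E_\Pi|F(x^0)-F(x^1)|^2\le\frac92\E_\Pi Q_{01}$ in every limit joining. Consequently, if $R$ is large and $x,x'\in X_0$ satisfy $d_R(x,x')\le\delta$, then $F(T^zx)-F(T^zx')$ has mean square at most $9\delta^2$ on $D_R$.

Define $\psi(x,\cdot)$ to be the orbit of $F$ at the centre of a ball containing $x$ if $x\in X_1$, and $0$ otherwise. This shows that $\rho(F)^2\le9\delta^2+\sup_{\mu(E)\le\varepsilon}\int_EF^2\,d\mu$. Letting $\varepsilon\to0$ gives $\rho(F)\le3\delta$. By Lemmas~\ref{l:lip} and~\ref{l:poly}(ii),
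\[
\Phi_*-\delta^3\le\Phi(u,v)\le A\bigl(\norm F_2-[F]_\sigma\bigr)\le3A\delta/\sigma .
\]
Letting $\delta\to0$ proves \eqref{e:goal}, and with it the proposition.
\end{proof}

\subsection*{The conditional law}

We now prove parts (i) and (ii) of Theorem~\ref{t:lines}. Let $\mathrm X$ be the configuration space with the law of $\xi$. No single slope has positive intensity, since by recurrence it would then occur infinitely often. For the moment, define $\eta:=\E(\xi\mid\cZ)$, and decompose it as in the theorem. Each $\eta_a$ has mass at most $1$, because there are no parallel lines.

Let $h:\R^d\to[0,1]$ be Lipschitz and compactly supported, and let $K$ contain the slopes in its support. Let $u_a$ be the value of $h$ at the line of slope $a$, or $0$ if there is no such line. Then $u$ is admissible for $m:=m_u$.

Partition $K$ into intervals $I_1,\dots,I_k$, and let $x^1,\dots,x^k$ be conditionally independent copies of $\xi$ over $\cZ$. Put $v_a:=u_a(x^j)$ for $a\in I_j$. In almost every ergodic component of this joining, $\cZ$-measurable functions agree on all coordinates. By Lemma~\ref{l:poly}(i), the function $\Sigma(u(x^1)-v)$ then has conditional expectation zero on the polynomial factor of the component. So Proposition~\ref{p:key} shows that $P(u(x^1))$ and $P(v)$ have the same mean there. Integrating over the components,
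\[
\E P(u)=\E\prod_j\E\bigl(P(u1_{I_j})\mid\cZ\bigr).
\]
By the Bonferroni inequalities and \eqref{e:pair}, the $j$th factor differs from $(1-\eta(h1_{I_j}))_+$ by at most $m(I_j)^2$ in $L^1$. Letting the mesh of the partition tend to zero, we obtain
\begin{equation}\label{e:gf}
\E\prod_{\ell\in\xi}\bigl(1-h(\ell)\bigr)=\E\Bigl(e^{-\eta^{\mathrm c}(h)}\prod_a\bigl(1-\eta_a(h)\bigr)\Bigr).
\end{equation}

Let $u^{\mathrm c}$ be the restriction of $u$ to the slopes with $\eta_a=0$. Almost surely, $x^1$ and $x^2$ share no such slope. Applying \eqref{e:pair} in each ergodic component gives
\[
\E\bigl(\eta^{\mathrm c}(h)^2\bigr)=\E\bigl(\Sigma u^{\mathrm c}(x^1)\,\Sigma u^{\mathrm c}(x^2)\bigr)=\bigl(\E\,\eta^{\mathrm c}(h)\bigr)^2 .
\]
Hence $\eta^{\mathrm c}$ is deterministic.

Let $\xi'$ be sampled from $\eta$ as described in part (i), and let $\mathrm X'$ be the system defined by the pair $(\eta,\xi')$. By \eqref{e:gf}, the processes $\xi'$ and $\xi$ have the same law. We claim that, modulo null sets,
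\begin{equation}\label{e:chain}
\cZ(\xi')\subset\cT(\xi')\subset\sigma(\eta)\subset\cZ(\mathrm X').
\end{equation}
The last inclusion follows from Lemma~\ref{l:poly}(i). The middle one is Kolmogorov's zero-one law, applied conditionally on $\eta$.

For the first inclusion we use two standard facts; see, e.g., \cite[Chapter~18]{glasner}. The Pinsker algebra of a finite-valued stationary process is its tail, and the Pinsker algebra of an increasing join of factors is the join of their Pinsker algebras. Apply them to $T^{(1,0)}$ and to an increasing generating sequence of finite partitions, each depending on a bounded region. They show that the Pinsker algebra of $\xi'$ lies in $\cT(\xi')$. It contains $\cZ(\xi')$ by Lemma~\ref{l:poly}(iii).

By Lemma~\ref{l:poly}(i), a function of $\xi'$ has the same conditional expectation on the first and last $\sigma$-algebras in \eqref{e:chain}, and hence on all four. Thus $\cT(\xi')=\cZ(\xi')$, and the conditional law of $\xi'$ given its tail is its conditional law given $\eta$. Since $\xi'$ has the law of $\xi$, parts (i) and (ii) follow.

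\subsection*{The dimension bound}

It remains to prove part (iii). Restrict $\xi$ to slopes in $K$ and marks in $K'$, and let $\lambda(da)\,db$ be its intensity. Put $\Omega_V:=K\times[0,V)\times K'$. Let $u_a$ be the indicator that $\xi\cap\Omega_1$ contains a line of slope $a$, and put $\hat u_a:=\eta_a(\Omega_1)$. These are line fields, and $F:=\Sigma\hat u$ belongs to $L^2(\cZ)$. Almost surely, every line of $\xi_{\mathrm s}\cap\Omega_1$ has $\hat u_a>0$.

Choose $s>0$, and then $k$ and $\varepsilon_1>0$, so that
\[
\E\sum_au_a1_{0<\hat u_a<2s}\le\varepsilon,\qquad\frac{\lambda(K)}{sk}\le\varepsilon,\qquad\frac{4\varepsilon_1^2}{s^2}\le\varepsilon .
\]
For large $R$, take an approximant $\psi_R$ of $F$ with at most $R^{C_1}$ values and error at most $\varepsilon_1$. Let $x^0,\dots,x^k$ have law $\mu$, share the same value of $\psi_R$, and be conditionally independent given this value. Every resulting limit joining $\Pi$, now of kind (b), is symmetric in the $x^j$. By \eqref{e:var} it satisfies
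\begin{equation}\label{e:close}
\E_\Pi\sum_a|\hat u_a(x^0)-\hat u_a(x^j)|^2=\E_\Pi|F(x^0)-F(x^j)|^2\le4\varepsilon_1^2 .
\end{equation}

Call a slope $a$ \emph{missed} if $u_a(x^0)=1$, $\hat u_a(x^0)>0$, and $u_a(x^j)=0$ for all $j\ge1$. Call it \emph{popular} if the mean of $\hat u_a(x^j)$ over $0\le j\le k$ is at least $s$. The expected number of popular slopes is at most $\lambda(K)/s$. By symmetry, the expected number of popular missed slopes is therefore at most $\lambda(K)/(s(k+1))\le\varepsilon$. For an unpopular missed slope, either $\hat u_a(x^0)<2s$, or $\hat u_a(x^0)$ exceeds the mean by more than $s$. Each case contributes at most $\varepsilon$, the second by \eqref{e:close}. So the expected number of missed slopes is at most $3\varepsilon$.

Let $\Theta_w$ count the lines of $\xi_{\mathrm s}(x^0)\cap\Omega_1$ for which no $\xi(x^j)$ with $j\ge1$ has a line with $|b|<2$ and slope difference less than $w$. By upper semicontinuity, $\limsup\Av_n\Theta_w\le3\varepsilon$ for every $w>0$. By Lemma~\ref{l:parallel}, there is $L$, independent of the sequence $R_n$, such that $\limsup\Av_n\Theta_{2L/R_n}\le4\varepsilon$.

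Now fix $V$ and sum over the translates by $(i,0)$, $0\le i<V$. For large $R$ we find $z\in D_R$ with the following property. Let $S$ be the set of slopes of the lines with $|b|<V+2$ in $T^zx^1,\dots,T^zx^k$. Then the expected number of lines of $\xi_{\mathrm s}(T^zx^0)\cap\Omega_V$ whose slope is farther than $2L/R$ from $S$ is at most $6\varepsilon V$.

We have $\E|S|\le6k\lambda(K)V$ and $\E|\xi\cap\Omega_V|^2=O(V^2)$. Replace $S$ by the empty set when $|S|>DV$. By the Markov and Cauchy--Schwarz inequalities, this costs at most $\varepsilon V$ if $D$ is large, independently of $V$. Finally, for each value of $\psi_R$, freeze $x^1,\dots,x^k$ at values that do at least as well as the conditional average. Then $S$ is a function of $T^zx^0$, which has law $\mu$, and it takes at most $R^{C_1}$ values. Taking $R=2L/\delta$ and $D>C_1$ proves (iii) with $7\varepsilon$ in place of $\varepsilon$. This completes the proof of Theorem~\ref{t:lines}.

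\section{Proof of Theorem \ref{t:main}}

We first verify the hypotheses of Theorem~\ref{t:lines}.

\begin{lemma}\label{l:intensity}
An ergodic $\ASL_d(\R)$-invariant point process has finite intensity.
\end{lemma}

\begin{proof}
The density of $\Lambda$, that is, its conditional intensity given the translation-invariant events, is $\ASL_d(\R)$-invariant and hence constant. Suppose that it is infinite. Let $\Lambda_r$ consist of the points at distance more than $r$ from all others. Its density $\varrho_r$ tends to infinity almost surely as $r\to0$. Given $n\ge1$, keep each point of $\Lambda_r$ independently with probability $\min(1,n/\varrho_r)$. For small $r$, this gives an $r$-separated process $\Lambda'\subset\Lambda$, invariant under rotations and translations, with density at most $n$ and intensity at least $n/2$.

Let $\gamma$ be the reduced second factorial moment measure of $\Lambda'$. It is rotation-invariant and vanishes on $\{|v|\le r\}$. By the ergodic theorem, $\gamma\{|v|\le s\}\le C_dn^2s^d$ for large $s$. Let $E:=[0,L]\times[0,L^{-1/(d-1)}]^{d-1}$ and $N:=|\Lambda'\cap E|$. The set $E-E$ occupies a proportion at most $C_dL^{-1}s^{1-d}$ of the sphere of radius $s$. So for large $L$,
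\[
\E\,N(N-1)\le\gamma(E-E)\le\frac{C_d}L\int_{r\le|v|\le2L}|v|^{1-d}\,d\gamma(v)\le C_d'n^2 .
\]
Since $\E N\ge n/2$, the Paley--Zygmund inequality shows that $N\ge n/4$ with probability bounded below independently of $n$. But $|\Lambda\cap E|\ge N$ has the law of $|\Lambda\cap[0,1]^d|$, which is almost surely finite. This is a contradiction for large $n$.
\end{proof}

The group \eqref{e:action} contains a closed non-compact subgroup of $\SL_d(\R)$. By the Howe--Moore theorem \cite{hm}, a function in $L^2$ that is fixed by this group is fixed by $\SL_d(\R)$. By Mautner's lemma it is then also fixed by the translations, each of which can be contracted to the identity by $\SL_d(\R)$. Hence $\Lambda$ is ergodic as a line process.

Next let $\nu$ be a locally finite random measure on $\R^d$ with rotation-invariant law. By Fubini's theorem, for almost every unit vector $e$ the set of pairs $x\ne x'$ with $(x-x')\cdot e=0$ is almost surely $\nu\otimes\nu$-null. By rotation invariance, this holds for the first coordinate vector. Thus, almost surely, the restriction of $\nu$ to each hyperplane $\{x_1=a\}$ is zero or a single atom. Taking $\nu=\Lambda$ shows that there are no parallel lines, so Theorem~\ref{t:lines} applies.

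The tail $\sigma$-algebra is $\ASL_d(\R)$-invariant, so $\eta=\E(\Lambda\mid\cT)$ is equivariant. Taking $\nu=\eta$ shows that every non-zero $\eta_a$ has the form $p_x\delta_x$. Therefore $\eta^{\mathrm c}$ is the non-atomic part of $\eta$. It is equivariant and deterministic, and so is a multiple of Lebesgue measure. Let $\Lambda_{\mathrm s}$ consist of the points of $\Lambda$ that are atoms of $\eta$, and put $\Lambda_{\mathrm P}:=\Lambda\setminus\Lambda_{\mathrm s}$. Parts (i) and (ii) now follow from Theorem~\ref{t:lines}(i).

For (iii), note that the unimodular map $\operatorname{diag}(r^{-1},r^{d-1},r^{-1},\dots,r^{-1})$ sends $[0,r)^d$ into $[0,1]\times[0,r^d)\times[0,1]^{d-2}$. Apply Theorem~\ref{t:lines}(iii) to the image of $\Lambda$, with $K=[0,1]$, $K'=[0,1]^{d-2}$ and $V=r^d$. We obtain a random set $S_1\subset\R$ with at most $Dr^d$ points and at most $\delta^{-D}$ values, where $D$ does not depend on $r$. On average, all but $\varepsilon r^d$ points of $\Lambda_{\mathrm s}\cap[0,r)^d$ have first coordinate within $r\delta$ of $S_1$. Orientation-preserving symmetries of the cube give such sets $S_2,\dots,S_d$ for the other coordinates. After rescaling $\varepsilon$ and $\delta$, the set $S:=S_1\times\dots\times S_d$ satisfies Definition~\ref{d:afd} with exponent $dD+1$. This completes the proof of Theorem~\ref{t:main}.

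\begin{proof}[Proof of Corollaries~\ref{c:main} and~\ref{c:lines}]
If $\Lambda$ is not Poisson, then $\Lambda_{\mathrm s}$ has intensity $\beta>0$. Take $D$ from Definition~\ref{d:afd} with $\varepsilon=\beta/2$. Given $k$, fix $r$ with $\beta r^d\ge4k$. For $\delta=2^{-j}$, let $n_j$ be the number of points of $\Lambda_{\mathrm s}\cap[0,r)^d$ within $\delta$ of $S$. Then $\E n_j\ge2k$, and all $n_j$ are dominated by one integrable variable. So $n_j\ge k$ with probability bounded below independently of $j$.

Let $U_j$ be the set of $k$-tuples whose entries are all within $2^{-j}$ of one of the possible values of $S$. It is covered by $O(2^{jD})$ balls of radius $O(2^{-j})$, so $E_k:=\limsup_jU_j$ has Hausdorff dimension at most $D$. With positive probability, $n_j\ge k$ for infinitely many $j$. In that case one of the finitely many $k$-tuples of distinct points of $\Lambda\cap[0,r)^d$ lies in $E_k$. For $k>D$ the set $E_k$ is Lebesgue null, so the $k$th correlation measure is not absolutely continuous.

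For line processes, apply the same argument to the slopes, using Theorem~\ref{t:lines}(iii).
\end{proof}

\section{Proof of Proposition \ref{p:farey}}

Embed $\ASL_d(\R)$ in $\SL_{d+1}(\R)$ by letting $(g,v)$ act as $(x,y)\mapsto(gx+yv,y)$. The set $\Lambda_{\mathrm F}$ is locally finite and depends equivariantly on $\mathcal L$. Hence its law is invariant, and it is mixing under translations by the Howe--Moore theorem. With positive probability, $\mathcal L$ contains linearly independent vectors $w_1,w_2$ with last coordinates in $(0,1/2]$. Then $w_1$, $w_2$ and $w_1+w_2$ give three distinct collinear points. So $\Lambda_{\mathrm F}$ is not Poisson.

We claim that almost surely no non-zero vector is a difference of two points of $\Lambda_{\mathrm F}$ in two ways. Write $\mathcal L=g\Z^{d+1}$, with $g$ Haar-distributed in a fundamental domain. The first and last rows $\alpha,\beta$ of $g$ have an absolutely continuous joint law. Suppose that $p_1-p_2=p_3-p_4$, where $p_i$ comes from the vector $gn_i$ with $n_i\in\Z^{d+1}$. Then
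\[
\frac{\alpha\cdot n_1}{\beta\cdot n_1}+\frac{\alpha\cdot n_4}{\beta\cdot n_4}=\frac{\alpha\cdot n_2}{\beta\cdot n_2}+\frac{\alpha\cdot n_3}{\beta\cdot n_3}.
\]
For fixed $n_i$, this has probability zero unless it is an identity of rational functions in $(\alpha,\beta)$. Proportional vectors give equal terms, and non-proportional vectors give terms with poles on different hyperplanes. An identity therefore forces $\{p_1,p_4\}=\{p_2,p_3\}$, which proves the claim.

Now let $S$ be a random cut-and-project set with compact window, coupled invariantly with $\Lambda_{\mathrm F}$. The difference set $S-S$ is locally finite. By the claim, for every $r$ the set $\Lambda_{\mathrm F}\cap S$ has only finitely many pairs of distinct points at distance at most $r$. A stationary random finite set is almost surely empty. Applying this to the points of these pairs shows that $\Lambda_{\mathrm F}\cap S$ has at most one point. Applying it once more shows that $\Lambda_{\mathrm F}\cap S$ is empty.

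\end{document}
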